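\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\Isom}{\mathrm{Isom}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Critical exponents and reflections]{Critical exponents, convex cocompact groups, \\ and reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the set of critical exponents of convex cocompact Kleinian groups in every dimension: each number in $[0,n]$ is the Hausdorff dimension of the limit set of a convex cocompact group acting on $\SSS^n$. For $n\leqslant 2$ this is classical and is proved by deforming Schottky groups, a method that cannot work for odd $n\geqslant 3$. We also show that in a fixed uniform arithmetic lattice of simplest type the exponents of convex cocompact subgroups are dense in $[0,n]$. The proofs follow the bottom of the Laplace spectrum through two operations: cutting along sparse families of hyperplanes, and doubling along movable ones.
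\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kleinian groups}
Let $n\geqslant 1$, and let $G$ be a discrete group of isometries of the hyperbolic space $\HH^{n+1}$. The orbits of $G$ accumulate on a closed subset $\Lambda(G)$ of the ideal boundary $\SSS^n$, called the \emph{limit set}. We put $\Omega(G)=\SSS^n\setminus\Lambda(G)$.

\begin{definition}
The \emph{critical exponent} $\delta(G)\in[0,n]$ is the infimum of those $s>0$ for which $\sum_{g\in G}e^{-s\,d(o,go)}$ converges, where $o\in\HH^{n+1}$ is any point.
\end{definition}

\begin{definition}
The group $G$ is \emph{convex cocompact} if it acts cocompactly on some non-empty closed convex subset of $\HH^{n+1}$.
\end{definition}

For a convex cocompact group, $\delta(G)$ is the Hausdorff dimension of $\Lambda(G)$ \cite{Sul79}. It will be convenient to work with the bottom $\lambda(G)$ of the $L^2$--spectrum of the Laplacian on $G\backslash\HH^{n+1}$. By the theorem of Elstrodt, Patterson and Sullivan \cite{Sul87},
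\begin{equation}\label{eq:EPS}
\lambda(G)=
\begin{cases}
\delta(G)\,(n-\delta(G)) & \text{if } \delta(G)\geqslant n/2,\\
n^2/4 & \text{if } \delta(G)\leqslant n/2.
\end{cases}
\end{equation}

\begin{definition}
A uniform lattice $\Gamma<\Isom(\HH^{n+1})$ is \emph{filled} if it preserves a locally finite family of hyperplanes all of whose complementary components are bounded.
\end{definition}

Cocompact reflection groups are filled by their mirrors. Uniform arithmetic lattices of simplest type, which exist in all dimensions, are filled as well (Lemma~\ref{lemma:arithmetic}).

\subsection{Outline and main theorems}
Our subject is the following realization problem.

\begin{question}\label{q:main}
Which numbers occur as Hausdorff dimensions of limit sets of convex cocompact groups acting on $\SSS^n$?
\end{question}

For $n=1$ and $n=2$ every number in $(0,n)$ occurs. Indeed, the dimension varies continuously in families of Schottky groups and approaches both ends of the interval; see \cite{McM} and \cite{Fur}, respectively.

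This argument does not extend to higher dimensions. Phillips and Sarnak \cite{PS} showed that for $n\geqslant3$ the exponents of classical Schottky groups stay away from $n$. For odd $n\geqslant 3$, Bowen \cite{Bo2} proved the same for all convex cocompact free groups. Exponents close to $n$ do occur: one cuts a large cover of an arithmetic manifold along a totally geodesic hypersurface. We know this construction from \cite{Mag}, where it is credited to McMullen; Li and Wise \cite{LW} proved an analogue for special cube complexes. However, it produces only countably many numbers, and says nothing about the gaps between them. Gaps are not absurd in this context: in quaternionic hyperbolic space a whole interval of exponents is missing, by a theorem of Corlette \cite{Cor}. We refer to \cite{Kap} for a survey of higher-dimensional Kleinian groups, and to \cite{Hou, LiuW} for recent work on those of small exponent.

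To our knowledge, Question~\ref{q:main} has not been answered for $n\geqslant 3$. We answer it in all dimensions.

\begin{maintheorem}\label{theorem:all}
For every $n\geqslant1$ and every $s\in[0,n]$ there is a torsion-free convex cocompact subgroup of $\Isom(\HH^{n+1})$ whose limit set has Hausdorff dimension $s$.
\end{maintheorem}

Two facts go into the proof. The first one produces a dense set of values.

\begin{proposition}\label{prop:dense}
Let $\Gamma$ be a torsion-free filled lattice and $A<\Gamma$ a convex cocompact subgroup. If $\lambda(A)\leqslant\mu<n^2/4$ and $\varepsilon>0$, then $A$ has a convex cocompact subgroup $A'$ with $\mu<\lambda(A')<\mu+\varepsilon$.
\end{proposition}

The second one attaches an interval to each of these values. Intervals attached to a dense set need not cover everything, so it is essential that their length is bounded from below.

\begin{lemma}\label{lemma:doubling}
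Let $G$ be a torsion-free convex cocompact group which is not a lattice, and let $0<b<n^2/4$. Then there is $c>0$ with the following property. If $A<G$ is convex cocompact and $\lambda(A)\leqslant b$, then every number in $[\lambda(A)-c,\lambda(A))$ equals $\lambda(\widetilde A)$ for some convex cocompact group $\widetilde A$ generated by $A$ and finitely many reflections.
\end{lemma}

One may also ask about the exponents of subgroups of one fixed group. Bowen \cite{Bo1} showed that the exponent of any convex cocompact free subgroup of $\Isom(\HH^{n+1})$ is a limit of exponents of convex cocompact free subgroups of any given lattice. This gives density in $[0,n]$ when $n\leqslant2$. Louvaris, Wise and Yehuda \cite{LWY} proved density for a free group acting on its Cayley tree. Coulon, Louvaris, Wise and Yehuda \cite{CLWY} realized all values by subgroups of free and surface groups, and the lower half of the interval by subgroups of an arbitrary hyperbolic group. Our next two results concern the upper half.

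\begin{maintheorem}\label{theorem:dense}
The critical exponents of convex cocompact subgroups of a filled lattice $\Gamma<\Isom(\HH^{n+1})$ have every point of $[n/2,n]$ in their closure. If $\Gamma$ is a uniform arithmetic lattice of simplest type, they are dense in $[0,n]$.
\end{maintheorem}

\begin{maintheorem}\label{theorem:subgroups}
Let $\Gamma<\Isom(\HH^{n+1})$ be a filled lattice. Then every number in $[0,n^2/4]$ equals $\lambda(G)$ for some subgroup $G<\Gamma$. In particular, every number in $(n/2,n]$ is the critical exponent of a subgroup of $\Gamma$.
\end{maintheorem}

Most of the subgroups in Theorem~\ref{theorem:subgroups} have to be infinitely generated, since $\Gamma$ is countable. This is also the reason why Lemma~\ref{lemma:doubling} leaves the lattice. The groups it produces are free products, and our method does not address the following question.

\begin{question}
Let $n\geqslant3$. Is every number in $(n-1,n)$ the Hausdorff dimension of a connected limit set of a convex cocompact group acting on $\SSS^n$?
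\end{question}

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the facts on spectra, combination theorems and hyperplanes that we need. Section~\ref{sec:proofs} contains the proofs of Proposition~\ref{prop:dense}, Lemma~\ref{lemma:doubling} and the three theorems. It ends with a remark on the number of abstract groups involved.

\section{Preliminaries}\label{sec:prelim}

\subsection{The bottom of the spectrum}
For a discrete group $G$, let $\cL(G)$ be the space of $G$--invariant Lipschitz functions on $\HH^{n+1}$ supported in $G\cdot K$ for some compact $K$. We write $\int_G$ for the integral over a fundamental domain of $G$. Then
\begin{equation}\label{eq:Rayleigh}
\lambda(G)=\inf_{0\neq f\in\cL(G)}\frac{\int_G|\nabla f|^2}{\int_G f^2}.
\end{equation}
Neither $\delta$ nor $\lambda$ changes on passing to a subgroup of finite index. All our groups are virtually torsion-free, so \eqref{eq:EPS} applies to them. It shows that $\lambda(G)\leqslant\lambda(A)$ whenever $A<G$.

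Let $p(x,\xi)$ denote the Poisson kernel, normalized so that $\nabla_x\log p(x,\xi)$ is the unit vector at $x$ pointing towards $\xi\in\SSS^n$.

\begin{theorem}[Patterson, Sullivan; see \cite{Sul79, Sul87}]\label{theorem:PS}
Let $A$ be a torsion-free convex cocompact group with $\delta=\delta(A)>n/2$. There is a finite positive measure $\nu$ on $\Lambda(A)$ such that
$$
f(x)=\int_{\Lambda(A)}p(x,\xi)^{\delta}\,d\nu(\xi)
$$
is $A$--invariant, $\int_A f^2=1$, and $-\Delta f=\lambda(A)f$.
\end{theorem}

Differentiating under the integral sign gives $|\nabla f|\leqslant\delta f$. Hence $f$ is a limit of functions from $\cL(A)$ in the Sobolev norm, and $\int_A|\nabla f|^2=\lambda(A)$.

\subsection{Cutting along hyperplanes}
The next lemma is an instance of the IMS localization formula \cite[Theorem 3.2]{CFKS}.

\begin{lemma}\label{lemma:cut}
Let $G$ be a discrete group preserving a family $\cW$ of hyperplanes whose pairwise distances are at least $2R>0$. Then some component $C$ of $\HH^{n+1}\setminus\bigcup\cW$ has a stabilizer $G_C$ with
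$$
\lambda(G_C)<\lambda(G)+R^{-2}.
$$
\end{lemma}

\begin{proof}
We may assume that $\cW\neq\varnothing$. For a component $C$, let $t_C$ be the signed distance to $\partial C$, negative in $C$ and truncated to the interval $[-R,R]$. Put
$$
\chi_C=\cos\Big(\frac{\pi}{4}+\frac{\pi\, t_C}{4R}\Big).
$$
The open $R$--neighbourhoods of the hyperplanes are disjoint. In each of them, only the two adjacent components $C$, $C'$ have non-zero functions, and $t_{C'}=-t_C$. Outside them, one of the functions equals $1$ and the others vanish. Therefore
$$
\sum_C\chi_C^2=1,\qquad \sum_C|\nabla\chi_C|^2\leqslant\frac{\pi^2}{16R^2}.
$$

Let $0\neq f\in\cL(G)$. A compact set meets the supports of only finitely many $\chi_C$, so $\chi_Cf\in\cL(G_C)$. Since $\sum_C\chi_C\nabla\chi_C=0$, we have
$$
\sum_C|\nabla(\chi_Cf)|^2=|\nabla f|^2+f^2\sum_C|\nabla\chi_C|^2 .
$$
Integrate this over a fundamental domain of $G$ and unfold. With $[C]$ running over the $G$--orbits of components, we obtain
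$$
\sum_{[C]}\int_{G_C}|\nabla(\chi_Cf)|^2\leqslant\int_G|\nabla f|^2+\frac{\pi^2}{16R^2}\int_Gf^2,
\qquad
\sum_{[C]}\int_{G_C}(\chi_Cf)^2=\int_Gf^2 .
$$
By \eqref{eq:Rayleigh}, $\inf_C\lambda(G_C)\leqslant\lambda(G)+\pi^2/(16R^2)$. It remains to note that $\pi^2<16$.
\end{proof}

\subsection{Combination theorems}
Call a closed half-space $B$ \emph{free} for $G$ if its closure $\overline B$ in $\HH^{n+1}\cup\SSS^n$ misses $\Lambda(G)$ and is disjoint from $g\overline B$ for all $g\in G\setminus\{1\}$.

A torsion-free convex cocompact group $G$ which is not a lattice has a free half-space. Indeed, $\Omega(G)\neq\varnothing$, and $G$ acts freely and properly on $\HH^{n+1}\cup\Omega(G)$. Given a free half-space $B$, choose the upper half-space model so that $B=\{|x|\leqslant1\}$, and put
$$
B(t)=\{|x|\leqslant e^{-t}\},\qquad t>0.
$$
The distance from $B(t)$ to $\partial B$ is $t$. Thus $B(t)$ is free, and its distinct $G$--translates are at least $2t$ apart.

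We use two standard forms of the Klein combination theorem; see \cite[Chapter VII]{Mas} and \cite{Kap}.

\begin{theorem}\label{theorem:Klein}
Let $A$ and $A'$ be convex cocompact groups.
\begin{itemize}
\item[\bf (1)] Let $B_1,\dots,B_k$ be free half-spaces for $A$ such that the sets $A\cdot\overline B_i$ are pairwise disjoint. Let $X$ be the complement of the interiors of all the half-spaces $aB_i$, $a\in A$. Then $A$ and the reflections in $\partial B_1,\dots,\partial B_k$ generate a convex cocompact group isomorphic to $A*\Z_2*\dots*\Z_2$. The images of $X$ under this group tile $\HH^{n+1}$, and the stabilizer of $X$ is $A$.
\item[\bf (2)] Let $B$ and $B'$ be the two half-spaces bounded by one hyperplane, with $B$ free for $A$ and $B'$ free for $A'$. Then $\langle A,A'\rangle\cong A*A'$ is convex cocompact. The images of $\HH^{n+1}\setminus A\cdot\mathrm{int}\,B$ and $\HH^{n+1}\setminus A'\cdot\mathrm{int}\,B'$ tile $\HH^{n+1}$, and the stabilizers of these two tiles are $A$ and $A'$.
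\end{itemize}
\end{theorem}

In both cases the tiles are glued along entire hyperplanes in the pattern of a tree. Convex cocompactness of the new group $\widetilde A$ amounts to compactness of $\widetilde A\backslash(\HH^{n+1}\cup\Omega(\widetilde A))$, and this space is assembled from closed subsets of the corresponding compact spaces for $A$ and $A'$.

\subsection{Lattices and hyperplanes}
The two lemmas below are well known; compare \cite{Long, BHW}. We include their short proofs.

Let $q$ be a quadratic form of signature $(n+1,1)$ over a totally real number field $k$, all of whose other Galois conjugates are positive definite. The automorphisms of $q$ over the ring of integers $\OOO_k$ give a lattice in $\Isom(\HH^{n+1})$. Lattices commensurable to it are called \emph{arithmetic of simplest type}. They are uniform when $q$ is anisotropic over $k$ \cite{BHC}, for instance when $q=-\sqrt2\,x_0^2+x_1^2+\dots+x_{n+1}^2$.

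\begin{lemma}\label{lemma:arithmetic}
A uniform arithmetic lattice $\Gamma$ of simplest type is filled.
\end{lemma}

\begin{proof}
The vectors of $\OOO_k^{n+2}$ on which $q$ takes a given value have bounded Galois conjugates. So only finitely many of them lie in any bounded subset of $\R^{n+2}$. It follows that the $\Gamma$--orbit of a hyperplane defined over $k$ is locally finite.

Let $K$ be a compact set with $\Gamma\cdot K=\HH^{n+1}$. Hyperplanes defined over $k$ are dense, so finitely many of them bound a compact polyhedron with $K$ in its interior. Take their $\Gamma$--orbits. Each complementary component meets a translate of $K$, and hence lies in a translate of the polyhedron.
\end{proof}

\begin{lemma}\label{lemma:sparse}
Let $\Gamma$ be a uniform lattice preserving a locally finite family $\cH$ of hyperplanes, and let $R>0$. There is a subgroup $\Gamma_R<\Gamma$ of finite index such that distinct members of $\cH$ in the same $\Gamma_R$--orbit are at least $2R$ apart.
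\end{lemma}

\begin{proof}
Write $r_H$ for the reflection in $H$. The family $\cH$ consists of finitely many $\Gamma$--orbits. So the group $\Delta=\langle\Gamma,\ r_H\mid H\in\cH\rangle$ is finitely generated and linear, hence residually finite by Malcev's theorem.

The pairs of distinct $H,H'\in\cH$ at distance less than $2R$ also form finitely many $\Gamma$--orbits. Thus there is a homomorphism $\varphi$ from $\Delta$ to a finite group with $\varphi(r_H)\neq\varphi(r_{H'})$ for all such pairs. Put $\Gamma_R=\Gamma\cap\ker\varphi$. For $\gamma\in\Gamma_R$ we have $\varphi(r_{\gamma H})=\varphi(r_H)$, so $(H,\gamma H)$ is not such a pair.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:dense}}
We descend from $A$ to the trivial group in steps that change $\lambda$ very little.

Let $\cH$ be a family of hyperplanes that fills $\Gamma$. Choose $R$ with $R^{-2}<\varepsilon$, and let $\cW_1,\dots,\cW_N$ be the orbits in $\cH$ of the group $\Gamma_R$ from Lemma~\ref{lemma:sparse}. Put $A_0=A\cap\Gamma_R$, so that $\lambda(A_0)=\lambda(A)$. Let $P_0$ be the open $1$--neighbourhood of a closed convex set on which $A$ acts cocompactly.

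We construct open convex sets $P_0\supset P_1\supset\dots\supset P_N$ such that $P_j$ is a component of
$$
P_0\setminus\bigcup(\cW_1\cup\dots\cup\cW_j),
$$
and such that the stabilizers $A_j$ of $P_j$ in $A_0$ satisfy
\begin{equation}\label{eq:step}
\lambda(A_j)<\lambda(A_{j-1})+\varepsilon .
\end{equation}

Suppose that $P_{j-1}$ has been found. The hyperplanes of $\cW_j$ that meet $P_{j-1}$ form an $A_{j-1}$--invariant family with pairwise distances at least $2R$. Let $C$ be the complementary component given by Lemma~\ref{lemma:cut} for this family and the group $A_{j-1}$.

Either $C=\HH^{n+1}$, or $\partial C$ contains a hyperplane that meets the open set $P_{j-1}$. In both cases $P_j=P_{j-1}\cap C$ is non-empty, and it is a component of the required kind. An element of $A_0$ preserves $P_j$ if and only if it preserves both $P_{j-1}$ and $C$. Hence $A_j=(A_{j-1})_C$, and \eqref{eq:step} holds.

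Each $A_j$ is convex cocompact. Indeed, write $\overline P_0=A_0\cdot K$ with $K$ compact. Since $\cH$ is locally finite, only finitely many $A_0$--translates of $\overline P_j$ meet $K$. So the elements $a\in A_0$ with $aK\cap\overline P_j\neq\varnothing$ form finitely many cosets $A_ja$, and $A_j$ acts cocompactly on $\overline P_j$.

The set $P_N$ misses all hyperplanes of $\cH$, so it is bounded. Thus $A_N$ is trivial, and $\lambda(A_N)=n^2/4>\mu$. On the other hand, $\lambda(A_0)\leqslant\mu$. If $j$ is the first index with $\lambda(A_j)>\mu$, then $\lambda(A_j)<\mu+\varepsilon$ by \eqref{eq:step}. Take $A'=A_j$. \qed

\subsection{Proof of Lemma~\ref{lemma:doubling}}
As in \cite{PS}, we regard the spectrum of a group generated with the help of reflections as a Neumann spectrum.

We first fix the constants, which depend only on $G$ and $b$. Let $s_0>n/2$ be defined by $s_0(n-s_0)=b$. Choose $D$ so large that
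$$
\kappa=1-\frac{n-s_0}{s_0\tanh^2D}>0 .
$$
Let $Q$ be a closed convex set on which $G$ acts cocompactly, and write its closed $D$--neighbourhood as $Q_D=G\cdot K$ with $K$ compact. Fix a free half-space $B$ for $G$, and a ball $K'\subset B(1)$. There is a constant $L$, depending only on $n$, $K$ and $K'$, such that
\begin{equation}\label{eq:Harnack}
\int_{gK}h^2\leqslant L\int_{gK'}h^2
\end{equation}
for every isometry $g$ and every positive function $h$ with $|\nabla\log h|\leqslant n$. We claim that
$$
c=\Big(\frac{n^2}{4}-b\Big)\frac{\kappa}{2L}
$$
has the required property.

Let $A<G$ be convex cocompact, with $\lambda=\lambda(A)\leqslant b$. Then $\delta=\delta(A)\geqslant s_0$. Let $f$ be the eigenfunction from Theorem~\ref{theorem:PS}.

\medskip
\emph{1. A definite part of the mass of $f^2$ lies in the translates of $B(1)$.}
Let $x$ be a point at distance $u>D$ from $Q$. Let $y\in Q$ be its nearest point, and $v$ the unit vector at $x$ pointing to $y$. The set $Q$ lies beyond the hyperplane through $y$ orthogonal to $[x,y]$, and hence so does $\Lambda(A)\subset\Lambda(G)$. By the formula for the angle of parallelism,
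$$
\langle\nabla_x\log p(x,\xi),v\rangle\geqslant\tanh u\qquad\text{for all }\xi\in\Lambda(A).
$$
Therefore $|\nabla f|\geqslant\delta\tanh D\cdot f$ outside $Q_D$. Let $m_0$ denote the integral of $f^2$ over $A\backslash Q_D$. Then
$$
\delta(n-\delta)=\int_A|\nabla f|^2\geqslant\delta^2\tanh^2D\cdot(1-m_0),
$$
which gives $m_0\geqslant\kappa$.

Now sum \eqref{eq:Harnack}, with $h=f$, over representatives $g$ of the cosets $Ag$ in $G$. We get $\sum_g\int_{gB(1)}f^2\geqslant\kappa/L$. So there are finitely many distinct cosets $Ag_1,\dots,Ag_k$ with
\begin{equation}\label{eq:mass}
m:=\sum_{i=1}^k\int_{g_iB(1)}f^2\geqslant\frac{\kappa}{2L}.
\end{equation}
The half-spaces $g_iB$ embed disjointly in $A\backslash\HH^{n+1}$. In particular, $m<1$.

\medskip
\emph{2. A family of groups.}
For $t>0$, let $A(t)$ be generated by $A$ and the reflections in the boundaries of $g_1B(t),\dots,g_kB(t)$. Let $X(t)$ be the complement of the interiors of all $ag_iB(t)$, $a\in A$. By Theorem~\ref{theorem:Klein}(1), the group $A(t)$ is convex cocompact, and its quotient space is $A\backslash X(t)$. Thus $\lambda(A(t))$ is the infimum of the Rayleigh quotients of compactly supported Lipschitz functions on $A\backslash X(t)$, with no condition imposed on the boundary.

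\medskip
\emph{3. The function $t\mapsto\lambda(A(t))$ is continuous.}
On $B$ use the coordinates $\rho=\log|x|\leqslant0$ and $\theta=x/|x|$. In them the hyperbolic metric is $(d\rho^2+|d\theta|^2)/\theta_{n+1}^2$.

For $t,t'>0$, apply the map $(\rho,\theta)\mapsto(\rho\,t'/t,\theta)$ in each $ag_iB$, transported there by $ag_i$, and use the identity elsewhere. This is an $A$--equivariant homeomorphism $X(t)\to X(t')$. It is bi-Lipschitz with constant $\max(t/t',t'/t)$, which tends to $1$ as $t'\to t$. Continuity follows from Step 2.

\medskip
\emph{4. We have $\lambda(A(t))>\lambda-t^{-2}$.}
The hyperplanes bounding $X(t)$ are at least $2t$ apart. The same holds for all their $A(t)$--translates, because a segment joining two of them crosses some tile from one of its walls to another. The complementary components are the interiors of the tiles, and their stabilizers are conjugate to $A$. So the inequality is Lemma~\ref{lemma:cut} applied to $A(t)$.

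\medskip
\emph{5. We have $\lambda(A(1))\leqslant\lambda-c$.}
Restrict $f$ to $g_iB(1)$ and double it across the bounding hyperplane. The result is a Sobolev function on $\HH^{n+1}$, where the bottom of the spectrum is $n^2/4$. Hence
$$
\int_{g_iB(1)}|\nabla f|^2\geqslant\frac{n^2}{4}\int_{g_iB(1)}f^2 .
$$
The restriction of $f$ to $A\backslash X(1)$ is a Sobolev limit of compactly supported functions, so it may serve as a test function in Step 2. Using \eqref{eq:mass}, we obtain
$$
\lambda(A(1))\leqslant\frac{\lambda-\frac{n^2}{4}m}{1-m}
=\lambda-\Big(\frac{n^2}{4}-\lambda\Big)\frac{m}{1-m}\leqslant\lambda-c .
$$

\medskip
By Steps 3--5 and the intermediate value theorem, $\lambda(A(t))$ takes every value in $[\lambda-c,\lambda)$ as $t$ runs over $[1,\infty)$. \qed

\subsection{Proof of Theorem~\ref{theorem:all}}\label{sec:A}
Suppose first that $n/2<s<n$, and put $\mu=s(n-s)\in(0,n^2/4)$. By Lemma~\ref{lemma:arithmetic} and Selberg's lemma, there is a torsion-free filled lattice $\Gamma$. We have $\lambda(\Gamma)=0$, so Proposition~\ref{prop:dense} gives a convex cocompact subgroup $G<\Gamma$ with
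$$
0<\lambda(G)<\mu .
$$
Since $\lambda(G)>0$, the group $G$ is not a lattice. Fix $b\in(\mu,n^2/4)$, and let $c$ be the constant of Lemma~\ref{lemma:doubling} for $G$ and $b$.

Now apply Proposition~\ref{prop:dense} a second time, starting from $G$. It gives a convex cocompact subgroup $A<G$ with
\begin{equation}\label{eq:window}
\mu<\lambda(A)<\min(b,\mu+c).
\end{equation}
By Lemma~\ref{lemma:doubling}, there is a convex cocompact group $\widetilde A$ with $\lambda(\widetilde A)=\mu$. As $\mu<n^2/4$, formula \eqref{eq:EPS} yields $\delta(\widetilde A)=s$. A torsion-free subgroup of finite index in $\widetilde A$ is the group we need.

It remains to treat the other values of $s$. A convex cocompact group acting on $\HH^{k+1}$, $k\leqslant n$, extends to one acting on $\HH^{n+1}$ with the same limit set. If $1<s<n$, then $k=\lfloor s\rfloor+1$ satisfies $k/2<s<k\leqslant n$, and the case already proved applies. The values $s=1$ and $s=n$ are given by uniform lattices, and $s=0$ by a cyclic group. Finally, the values $0<s<1$ are given by the Fuchsian groups of pairs of pants \cite{McM}. \qed

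\subsection{Proof of Theorem~\ref{theorem:dense}}
A subgroup of finite index in a filled lattice is filled, so we may assume that $\Gamma$ is torsion-free. By Proposition~\ref{prop:dense} with $A=\Gamma$, the values of $\lambda$ on convex cocompact subgroups are dense in $[0,n^2/4]$. The first assertion follows from \eqref{eq:EPS}.

Let $\Gamma$ be arithmetic of simplest type, and let $1\leqslant j\leqslant n$. The stabilizer in $\Gamma$ of a subspace $\HH^{j+1}$ defined over the ground field acts on it faithfully, as a uniform arithmetic lattice of simplest type. The critical exponent of a subgroup of this stabilizer, and its convex cocompactness, can be checked in $\HH^{j+1}$. So the closure of the set of exponents contains every interval $[j/2,j]$, and these cover $[1/2,n]$.

For the remaining interval, apply the theorem of Bowen \cite{Bo1} recalled in the introduction to the Fuchsian lattice obtained for $j=1$. Since the exponents of Fuchsian Schottky groups fill $(0,1)$, the closure contains $[0,1]$. \qed

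\subsection{Proof of Theorem~\ref{theorem:subgroups}}
Again we may assume that $\Gamma$ is torsion-free. The values $0$ and $n^2/4$ are attained by $\Gamma$ and by the trivial group. Fix $0<\mu<n^2/4$, and call a subgroup $A<\Gamma$ \emph{small} if it is convex cocompact and $\lambda(A)>\mu$.

We claim that for small $A$ and $A'$ there is $\gamma\in\Gamma$ such that $\langle A,\gamma A'\gamma^{-1}\rangle$ is small. Neither group is a lattice, so they have free half-spaces $B$ and $B'$. Choose $t$ with
$$
\min(\lambda(A),\lambda(A'))-t^{-2}>\mu .
$$
The pairs of fixed points of loxodromic elements of $\Gamma$ are dense in $\SSS^n\times\SSS^n$. Hence a high power $\gamma$ of a suitable such element maps the complement of $B'(t)$ into $B(t)$. The half-space opposite to $B(t)$ then lies in $\gamma B'(t)$. So it is free for $\gamma A'\gamma^{-1}$, and its translates under this group are at least $2t$ apart.

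By Theorem~\ref{theorem:Klein}(2), the group $\langle A,\gamma A'\gamma^{-1}\rangle$ is convex cocompact. The walls of the associated tiling are at least $2t$ apart, and the stabilizers of the tiles are conjugate to $A$ or to $A'$. Lemma~\ref{lemma:cut} now proves the claim.

By Proposition~\ref{prop:dense}, there are small groups $A_j$ with $\lambda(A_j)<\mu+1/j$. Using the claim repeatedly, we build small groups $G_1<G_2<\dots$ such that $G_j$ contains a conjugate of $A_j$. Let $G=\bigcup_jG_j$. Then $\lambda(G)\leqslant\lambda(A_j)$ for all $j$, so $\lambda(G)\leqslant\mu$.

For the opposite inequality, let $0\neq f\in\cL(G)$ be supported in $G\cdot K$, with $K$ compact. For large $j$, the group $G_j$ contains the finitely many $g\in G$ with $d(K,gK)\leqslant1$. Then $G\cdot K$ is the union of the sets $gG_j\cdot K$, $gG_j\in G/G_j$, which are at mutual distances at least $1$. The function equal to $f$ on $G_j\cdot K$ and to $0$ elsewhere therefore belongs to $\cL(G_j)$, and it has the same Rayleigh quotient as $f$. This quotient is at least $\lambda(G_j)>\mu$. Hence $\lambda(G)=\mu$. The assertion about exponents follows from \eqref{eq:EPS}. \qed

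\subsection{A remark on isomorphism types}
The groups $A(t)$ in the proof of Lemma~\ref{lemma:doubling} are all isomorphic, and by \eqref{eq:window} the target $\mu$ lies in the interior of the interval swept out by $\lambda(A(t))$. Thus every $s\in(n/2,n)$ has a neighbourhood realized by convex cocompact representations of a single group. By compactness, finitely many abstract groups suffice to realize all exponents in any closed subinterval of $(n/2,n)$. Each of them is a free product of a subgroup of one fixed arithmetic lattice with finitely many copies of $\Z_2$.

\end{document}
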